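# Stringy Euler numbers detect smoothness: a proof of the Batyrev–Moreau conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batyrev and Moreau conjectured that a locally factorial spherical variety $X$ with projective closed orbits satisfies $e_{\rm st}(X)\ge e(X)$, with equality exactly when $X$ is smooth. We prove this, assuming only that $X$ is $\mathbb Q$-Gorenstein instead of locally factorial. More precisely, the local stringy Euler number at any point is at least the order of the regional fundamental group, with equality exactly at quotient singularities. We also prove the smoothness criterion for Schubert varieties.

## 1. Introduction

We work over $\mathbb C$. A normal variety with an action of a connected reductive group $G$ is *spherical* if a Borel subgroup has an open orbit. We write $e$ for the topological Euler number and $e_{\rm st}$ for Batyrev's stringy Euler number.

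**Conjecture** (Batyrev–Moreau [BM, Conjecture 6.7]). *Let $X$ be a locally factorial spherical variety whose closed orbits are projective. Then $e_{\rm st}(X)\ge e(X)$, with equality if and only if $X$ is smooth.*

### Previous results

The toric case follows from Batyrev's volume formula [Ba1]. Batyrev and Moreau proved the conjecture for horospherical varieties [BM, Theorem 5.3]. Langlois, Pech and Raibaut proved an analogue for certain horospherical varieties of complexity one [LPR].

For arbitrary projective $\mathbb Q$-Gorenstein spherical varieties, Batyrev and Gagliardi proved that $e_{\rm st}(X)$ is positive and decreases along the equivariant Mori program. They suggested the stronger bound $\dim X+1$ [BG, Remark 1.2].

Combinatorial smoothness criteria of a different kind are due to Gagliardi [Ga2] and to Gagliardi, Hofscheier and Pearson [GHP]. The latter paper, from 2026, still records the stringy criterion as a conjecture.

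### New results

Let $e_{\rm st}(X,x)$ be the local stringy Euler number, recalled in §2. Let $\pi_1^{\rm reg}(X,x)$ be the fundamental group of the smooth locus of a small analytic neighbourhood of $x$.

**Theorem A.** *Let $x$ be a point of a $\mathbb Q$-Gorenstein spherical variety $X$.*

1. *We have $e_{\rm st}(X,x)\ge1$, with equality if and only if $X$ is smooth at $x$.*
2. *We have $e_{\rm st}(X,x)\ge|\pi_1^{\rm reg}(X,x)|$, with equality if and only if the germ $(X,x)$ is a quotient of a smooth germ by a finite group.*

**Theorem B.** *Every $\mathbb Q$-Gorenstein spherical variety satisfies $e_{\rm st}(X)\ge e(X)$. If its closed orbits are projective, equality holds if and only if $X$ is smooth. If $X$ is projective, then $e_{\rm st}(X)\ge\dim X+1$.*

Theorem B contains the Batyrev–Moreau conjecture and the spherical case of the bound suggested in [BG]. Some hypothesis on closed orbits is needed for the equality statement, since both numbers vanish for $X\times\mathbb C^*$.

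**Theorem C.** *Statement (1) of Theorem A holds for every $\mathbb Q$-Gorenstein Schubert variety $X\subseteq G/P$. Hence $e_{\rm st}(X)\ge e(X)$, with equality if and only if $X$ is smooth.*

### Method

Following Gagliardi's work on Cox rings [Ga1], we reduce a smoothness criterion to affine spherical varieties with a fixed point, in our case by taking slices. His reduction keeps track of a commuting diagonalizable group, possibly disconnected, which acts by scalars on Borel eigenfunctions.

We use similar pairs as the objects of an induction on dimension. Their invariant is a normalized orbifold stringy Euler number in the spirit of [Ba2]. In §3 we express its value at the fixed point as a weighted sum of its values along the invariant curves. In §4 we show that the weights sum to at least $1$, by a Hilbert series argument modelled on that of Kobayashi and Ochiai [KO]. No case-by-case classification is used.

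## 2. Stringy Euler numbers

Let $X$ be a klt variety. A *resolution* is a projective birational morphism $\pi\colon Z\to X$ with $Z$ smooth, together with smooth divisors $E_i$ whose sum is reduced with simple normal crossings, such that
$$K_Z=\pi^*K_X+\sum_i(a_i-1)E_i .$$
The $E_i$ may be disconnected or empty, and all $a_i>0$. If a group $L$ acts on $X$, an *$L$-resolution* is an equivariant resolution in which every $E_i$ is $L$-stable. Put
$$F_x=\pi^{-1}(x),\qquad w(z)=\prod_{i:\,z\in E_i}\frac1{a_i},\qquad e_{\rm st}(X,x)=\int_{F_x}w\,de .$$
Here $\int\varphi\,de=\sum_c c\,e(\varphi^{-1}(c))$ for a constructible function $\varphi$. The global invariant is
$$e_{\rm st}(X)=\int_Zw\,de=\int_Xe_{\rm st}(X,x)\,de .$$

The local number is independent of the resolution and is unchanged by smooth pull-back. The same definitions and facts apply to pairs $(X,\Delta)$ with positive log discrepancies, where $\Delta$ need not be effective [Ba2, dFLNU].

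If a torus $T$ acts on a variety $Y$ and $\varphi$ is an invariant constructible function, then
$$\int_Y\varphi\,de=\int_{Y^T}\varphi\,de. \tag{1}$$

Let a diagonalizable group $H$ act on $X$, and fix an $H$-resolution. Define
$$\varepsilon_H(x)=\int_{F_x}\frac{w(z)}{|H_x\cdot z|^2}\,de(z),$$
where $H_x$ is the stabilizer of $x$ and $1/\infty=0$. The integrand is constructible, because only finitely many stabilizers occur.

**Lemma 2.1.** *Suppose $H$ fixes $x$, and let $A\subseteq H$ be a closed subgroup with $H=A\cdot H^\circ$. Then $\varepsilon_H(x)=\varepsilon_A(x)$. In particular, $\varepsilon_H(x)=e_{\rm st}(X,x)$ if $H$ is connected.*

*Proof.* The two integrands are $H^\circ$-invariant and agree at the $H^\circ$-fixed points. Apply (1). ∎

We need one more additive invariant. If $E(Y;u,v)$ is the Hodge–Deligne polynomial, put
$$e'(Y)=\frac{d}{du}E(Y;u,1)\Big|_{u=1}.$$
Then $e'((\mathbb C^*)^k)$ is $1$ for $k=1$ and $0$ otherwise. If $Y\to Y_0$ is a $\mathbb C^*$-torsor, then $e'(Y)=e(Y_0)$.

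## 3. A recursion on cones

Let $H$ be diagonalizable and put $T=H^\circ$. A function or form $f$ has *weight* $\lambda$ if $h^*f=\lambda(h)f$ for all group elements $h$.

Let $S=\operatorname{Spec}R$ be an affine $H$-variety of dimension $n\ge1$. A cocharacter $\xi$ of $T$ is *contracting* if it induces a grading $R=\bigoplus_{k\ge0}R_k$ with $R_0=\mathbb C$. We call $S$ a *cone* if such a $\xi$ exists. The contracting cocharacters are then the lattice points of an open convex cone. The vertex $o\in S$ is the only $T$-fixed point.

A *ray* is a one-dimensional $H$-orbit $O\subset S$. We use the following notation:

- $H_O$ is the common stabilizer of the points of $O$.
- $m_O=[H:TH_O]$ is the number of components of $O$.
- $\chi_O$ is the character of $T$ with kernel $T\cap H_O$ that is positive on contracting cocharacters.

A $T$-eigenfunction that does not vanish identically on $O$ has weight in $\mathbb Z_{\ge0}\chi_O$.

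The next lemma is standard; compare [Br2].

**Lemma 3.1.** *If a cone $S$ has finitely many rays, then a closed $T$-stable subset $W\subseteq S$ of dimension $k$ contains at least $k$ one-dimensional $T$-orbits.*

*Proof.* If $k\ge1$, Borel's fixed point theorem on the projective quotient $(W\setminus o)/\xi(\mathbb C^*)$ gives one such orbit. For each such orbit in $W$, choose a $T$-eigenfunction that vanishes at $o$ but not on that orbit. The common zero set of these functions in $W$ contains no one-dimensional orbit, so it is $\{o\}$. Hence there are at least $k$ functions. ∎

Suppose now that $S$ is klt and $rK_S$ is Cartier, with $r\geq1$. By the graded Nakayama lemma, $\omega_S^{[r]}$ is generated by a $T$-eigenform $s$. We write its weight as $r\kappa$, where $\kappa$ is a rational character of $T$.

**Proposition 3.2.** *Let $S$ be a klt cone with finitely many rays, and let $\pi\colon Z\to S$ be an $H$-resolution with $Z^T$ finite. Choose a point $x_O$ on each ray. Then $\varepsilon_H(o)>0$ and*
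$$\varepsilon_H(o)\,\kappa=\sum_O\frac{\varepsilon_H(x_O)}{m_O}\,\chi_O. \tag{2}$$

*Proof.* Put $F=F_o$. This projective fibre contains $Z^T$, and $Z^T\neq\emptyset$ by Borel's theorem. By (1),
$$\varepsilon_H(o)=\sum_{p\in Z^T}\frac{w(p)}{[H:H_p]^2}>0. \tag{3}$$

It suffices to check (2) on those contracting $\xi$ whose image lies in none of the finitely many stabilizers $T_z\ne T$, for $z\in Z$. Fix such a $\xi$. Its fixed locus in $Z$ is $Z^T$.

For $z\in Z$ with $\dim Hz=1$, let $m(z)$ be the number of components of $Hz$, and let $d(z)$ be the order of $\{t\in\mathbb C^*:\xi(t)z=z\}$. Define
$$\varphi(z)=\begin{cases}w(z)\,d(z)/m(z)^2&\text{if }\dim Hz=1,\\0&\text{otherwise.}\end{cases}$$
We compute $\int_{Z\setminus F}\varphi\,de'$ in two ways.

*First computation.* For $p\in Z^T$, let $Z_p^+$ and $Z_p^-$ be the sets of $z$ such that $\xi(t)z\to p$ as $t\to0$ and as $t\to\infty$, respectively. Since $\pi$ is proper and $\xi$ is contracting,
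$$Z=\bigsqcup_pZ_p^+,\qquad F=\bigsqcup_pZ_p^- .$$

By Sumihiro's theorem, $p$ has an $H_p$-stable affine neighbourhood. This neighbourhood contains $Z_p^\pm$. On it choose $H_p$-eigenfunctions $x_1,\dots,x_n$ that are local coordinates at $p$, such that each $E_i$ through $p$ is defined near $p$ by one of them. Put $b_j=a_i$ if $x_j$ defines $E_i$, and $b_j=1$ otherwise. Let $d_j\ne0$ be the $\xi$-degree of $x_j$.

Near $p$, the form $\pi^*s$ is a unit times $\prod_jx_j^{r(b_j-1)}(dx_1\wedge\dots\wedge dx_n)^{\otimes r}$. Comparing degrees gives
$$\langle\kappa,\xi\rangle=\sum_jb_jd_j. \tag{4}$$

By [BB], the $x_j$ with $\pm d_j>0$ identify $Z_p^\pm$ with an affine space, and the other $x_j$ vanish on it. A divisor $E_i$ not containing $p$ misses $Z_p^\pm$. If $x_j$ defines $E_i$ near $p$, then $E_i\cap Z_p^\pm=\{x_j=0\}$, because both sets are $\xi$-stable. Also $H_z\subseteq H_p$ for $z\in Z_p^\pm$. Therefore $\varphi(z)$ depends only on which coordinates of $z$ are nonzero.

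The resulting strata are tori, so only the punctured coordinate axes contribute to $\int\varphi\,de'$. On the $j$-th axis,
$$w(z)=w(p)b_j,\qquad d(z)=|d_j|,\qquad m(z)=[H:H_p].$$
The last equality holds because $H_p$ preserves the punctured axis and $T$ acts transitively on it, so that $TH_z=H_p$. Thus
$$\int_{Z_p^+}\varphi\,de'-\int_{Z_p^-}\varphi\,de'=\frac{w(p)}{[H:H_p]^2}\sum_jb_jd_j .$$
Summing over $p$ and using (3) and (4), we obtain
$$\int_{Z\setminus F}\varphi\,de'=\varepsilon_H(o)\langle\kappa,\xi\rangle .$$

*Second computation.* Outside $F$, the function $\varphi$ is supported over the rays. Fix a ray $O$ and put $x=x_O$. Partition $F_x$ into $H_x$-stable locally closed sets $F'$ on which $w$ and the stabilizer $H'=H_z$ are constant. If $k=[H_x:H']$ is infinite, then $F'$ contributes neither to $\varepsilon_H(x)$ nor to the integral.

Suppose $k$ is finite, and take $z\in F'$. The variety $HF'\cong H\times^{H_x}F'$ is a torsor under $T/(T\cap H')\cong\mathbb C^*$ over
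$$\bigl(H/TH'\times F'\bigr)\big/(H_x/H').$$
The group $H_x/H'$ acts freely on $F'$, so $e'(HF')=m(z)e(F')/k$. The covering $Hz\to O$ has degree
$$k=\frac{m(z)}{m_O}\cdot\frac{\langle\chi_O,\xi\rangle}{d(z)} .$$
Consequently
$$\int_{HF'}\varphi\,de'=\frac{w(z)d(z)e(F')}{m(z)\,k}=\frac{\langle\chi_O,\xi\rangle}{m_O}\cdot\frac{w(z)e(F')}{k^2}.$$
Summing over $F'$ and $O$ gives the value on $\xi$ of the right side of (2). ∎

**Example.** For odd $k$, consider the spherical $SO_3\times\mathbb C^*$-variety $xy+z^2=t^k$, graded with degrees $(k,k,k,2)$. The rays of a maximal torus lie in the smooth locus. They are two axes of degree $k$ and a cuspidal curve of degree $1$. Since $\langle\kappa,\xi\rangle=k+2$, formula (2) gives $e_{\rm st}(S,o)=(2k+1)/(k+2)$.

## 4. The weights of the rays

**Proposition 4.1.** *Let $S$ be a klt cone with finitely many rays. For every contracting $\xi$,*
$$\sum_O\frac{\langle\chi_O,\xi\rangle}{m_O}\ \ge\ \langle\kappa,\xi\rangle. \tag{5}$$
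*If equality holds for all contracting $\xi$, and $S$ is smooth along every ray, then $S$ is smooth.*

*Proof.* Consider the Hilbert series $\mathsf h=\sum_\lambda(\dim R_\lambda)\lambda$, summed over the characters of $H$.

Suppose that $H$-eigenfunctions of weights $\lambda_1,\dots,\lambda_k$ have common zero set $\{o\}$. Then $R$ is finite over the algebra they generate. Hence
$$\mathsf h\cdot\prod_i(1-\lambda_i)\ \text{ is a regular function on }H. \tag{6}$$
So $\mathsf h$ is a rational function on each component of $H$. For $g\in H$, the rational function $\mathsf h(g\xi(t))$ is defined, and its power series at $t=0$ has constant term $1$.

**Step 1. The poles of $\mathsf h$ are simple and lie in $\bigcup_OH_O$.**

If $g\notin\bigcup_OH_O$, then $S^g=\{o\}$ by Lemma 3.1. The set $S^g$ is cut out by eigenfunctions whose weights satisfy $\lambda(g)\ne1$. By (6), $\mathsf h$ is regular at $g$.

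Now let $V$ be a component of some $H_O$. It is a coset of the codimension one subtorus $T'=H_O^\circ$. The set $S^{T'}\setminus o$ is a finite union of rays.

There is an $H$-eigenfunction $f_0$ of positive degree with no zero on this set. Indeed, graded prime avoidance gives a $\xi$-homogeneous function with this property. Its $T'$-invariant component is a $T$-eigenfunction with the same restriction to $S^{T'}$. Take the product of the translates of that component by representatives of $H/T$.

Next, cut out $S^{T'}$ by $H$-eigenfunctions $f_1,\dots,f_k$ whose weights are nontrivial on $T'$. Apply (6) to $f_0,\dots,f_k$. The factors $1-\lambda_i$ with $i\ge1$ do not vanish identically on $V$, and $1-\lambda_0$ has only simple zeros. This proves Step 1.

**Step 2. The inequality.**

The ring $R$ is Cohen–Macaulay, because $S$ is klt. Dualizing an $H$-equivariant free resolution of $R$ over a polynomial ring gives Stanley's reciprocity formula
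$$\mathsf h(y)=(-1)^n\,\mathsf h_\omega(y^{-1}).$$
Here $\mathsf h_\omega$ is the Hilbert series of $\Gamma(S,\omega_S)$; compare [BH, §4.4].

Every nonzero homogeneous $\eta\in\Gamma(S,\omega_S)$ satisfies $\eta^{\otimes r}\in Rs$, so its degree is at least $\langle\kappa,\xi\rangle$. Writing $\deg$ for the order of growth at $t=\infty$, we get
$$\deg\mathsf h(g\xi(t))\le-\langle\kappa,\xi\rangle. \tag{7}$$

Extend each $\chi_O$ to a character $\tilde\chi_O$ of $H/H_O$. The subgroup $H_O$ meets $gT$ exactly when $g\in TH_O$. By Step 1,
$$P_g=\mathsf h\cdot\prod_{O:\ g\in TH_O}(1-\tilde\chi_O)$$
is regular on $gT$. Hence $P_g(g\xi(t))$ is a Laurent polynomial. It is also a power series with constant term $1$, so it is a nonzero polynomial. By (7),
$$0\le\deg P_g(g\xi(t))\le\sum_{O:\ g\in TH_O}\langle\chi_O,\xi\rangle-\langle\kappa,\xi\rangle. \tag{8}$$
Average (8) over representatives $g$ of $H/T$. A ray $O$ occurs for a fraction $1/m_O$ of them. This gives (5).

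**Step 3. The Hilbert series in the case of equality.**

Assume the hypotheses of the last assertion. Then the right side of (8) vanishes for all $g$ and $\xi$. Every ray occurs for $g=1$, so every ray occurs for every $g$. Thus all $m_O=1$, and from now on we consider only the action of $T$.

We also have $P_1(\xi(t))=1$ for every contracting $\xi$. The images of these cocharacters have Zariski dense union in $T$, so
$$\mathsf h|_T=\prod_O(1-\chi_O)^{-1}.$$
The pole of $\mathsf h(\xi(t))$ at $t=1$ has order $n$. Hence there are exactly $n$ rays $O_1,\dots,O_n$. Their characters $\chi_1,\dots,\chi_n$ are pairwise nonproportional, since otherwise $\mathsf h$ would have a multiple pole along a divisor.

Fix a contracting $\xi$. Choose a cocharacter $\mu$ for which the numbers $c_j=\langle\chi_j,\mu\rangle/\langle\chi_j,\xi\rangle$ are distinct, and number the rays so that $c_1<\dots<c_n$. Let $\ell_i$ be a cocharacter that is a positive multiple of $\mu-c_i\xi$. Then $\langle\chi_j,\ell_i\rangle$ has the sign of $j-i$. In particular, $\ell_i$ fixes $O_i$ pointwise.

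**Step 4. For $x\in O_i$, the part of $T_x^*S$ with nonnegative $\ell_i$-weights has dimension at most $n-i+1$.**

The fixed locus of $\ell_i$ contains only one ray, so it has dimension one by Lemma 3.1. Since $S$ is smooth at $x$, the zero weight space of $T_x^*S$ has dimension one.

For each $j$, choose an eigenfunction $u_j$ that does not vanish on $O_j$ and has weight a positive multiple of $\chi_j$. It vanishes on all the other rays. Let $W$ be the reduced zero set of $u_{i+1},\dots,u_n$. Then $x\in W$ and $\dim_xW\ge i$.

The functions $u_1,\dots,u_n$ have common zero set $\{o\}$. So $\mathbb C[W]$ is integral over the subalgebra generated by $u_1,\dots,u_i$, whose $\ell_i$-weights are nonpositive. A homogeneous integral equation shows that any element of $\mathbb C[W]$ of positive $\ell_i$-weight is nilpotent, hence zero.

Thus $T_x^*W$ is a quotient of $T_x^*S$ of dimension at least $i$, with only nonpositive weights. It follows that $T_x^*S$ has at least $i-1$ negative weights, counted with multiplicity. This proves Step 4.

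**Step 5. Smoothness.**

We construct inductively a regular sequence $f_1,\dots,f_n$ in $R$ such that $f_j$ has weight $\chi_j$ and does not vanish on $O_j$.

Suppose $f_1,\dots,f_{i-1}$ have been constructed, and put $Q=R/(f_1,\dots,f_{i-1})$. This ring is Cohen–Macaulay of pure dimension $n-i+1$, with Hilbert series $\prod_{j\ge i}(1-\chi_j)^{-1}$. The rays in $\operatorname{Spec}Q$ are exactly $O_i,\dots,O_n$. By Lemma 3.1, every irreducible component contains all of them.

The Hilbert series shows that all $\ell_i$-weights of $Q$ are nonnegative. By Step 4, $\operatorname{Spec}Q$ is smooth along $O_i$. It is therefore irreducible and generically reduced. Being Cohen–Macaulay, $Q$ is a domain.

The Hilbert series also shows that $\dim Q_{k\chi_i}=1$ for all $k\ge0$. Choose $f_i\in R_{\chi_i}$ with nonzero image in $Q$. It is a nonzerodivisor on $Q$. The image of $u_i$ in $Q$ is a scalar multiple of a power of $f_i$, so $f_i$ does not vanish on $O_i$. This completes the induction.

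The ring $R/(f_1,\dots,f_n)$ has Hilbert series $1$. Hence the $n$ elements $f_j$ generate $R$, and $S\cong\mathbb C^n$. ∎

**Corollary 4.2.** *In the setting of Proposition 3.2, suppose that each point $x$ on a ray satisfies $\varepsilon_H(x)\ge1$, with equality only if $S$ is smooth at $x$. Then $\varepsilon_H(o)\ge1$, with equality only if $S$ is smooth.*

*Proof.* There is at least one ray, so (2) and $\varepsilon_H(o)>0$ give $\langle\kappa,\xi\rangle>0$ for every contracting $\xi$. By (2) and (5),
$$\varepsilon_H(o)\langle\kappa,\xi\rangle=\sum_O\varepsilon_H(x_O)\frac{\langle\chi_O,\xi\rangle}{m_O}\ \ge\ \sum_O\frac{\langle\chi_O,\xi\rangle}{m_O}\ \ge\ \langle\kappa,\xi\rangle .$$
If $\varepsilon_H(o)=1$, both inequalities are equalities for all contracting $\xi$. Then $S$ is smooth along the rays, and Proposition 4.1 shows that $S$ is smooth. ∎

## 5. Contractions and slices of spherical varieties

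Let $G$ be connected reductive with Borel subgroup $B$. We use the following standard facts; a general reference is [Ti].

- **(S1)** A spherical variety has finitely many $B$-orbits, so each of its $G$-orbits is spherical. The coordinate ring of an affine spherical variety is a multiplicity-free $G$-module.
- **(S2)** A $\mathbb Q$-Gorenstein spherical variety is klt [Pa, Proposition 5.6].
- **(S3)** A $G$-invariant valuation is determined by its values on $B$-eigenfunctions, and so by a linear form on their weight lattice $M$. The forms so obtained make up the cone $\mathcal V=\{v:v(\sigma)\le0\text{ for all }\sigma\in\Sigma\}$. The spherical roots $\sigma\in\Sigma$ are linearly independent nonnegative combinations of simple roots. For a Weyl-invariant scalar product, $(\sigma,\tau)\le0$ whenever $\sigma\ne\tau$ [Kn, Br1].
- **(S4)** If $Bx$ is open in $Gx$, then $B_x$ lies in a reductive subgroup of $G_x$. This is part of the local structure theorem [BLV].

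We also use the fact that a maximal torus of $G$ has finitely many fixed points on any $G$-orbit.

The next two lemmas are variants of known results; compare [GH, §7] and [BLV]. We prove them because we need compatibility with resolutions and with disconnected groups.

**Lemma 5.1.** *Let $S$ be an affine spherical $G$-variety of positive dimension with a fixed point $o$. Then $S$ has a contracting $\mathbb C^*$-action that commutes with $G$ and with every $G$-automorphism of $S$. If $S$ is $\mathbb Q$-Gorenstein, every $G$-resolution is a $(G\times\mathbb C^*)$-resolution.*

*Proof.* Write $\mathbb C[S]=\bigoplus_{\lambda\in M^+}V_\lambda$ as a sum of simple modules. The ideal of $o$ is $\bigoplus_{\lambda\ne0}V_\lambda$. A prime divisor over $o$ in the normalized blow-up of $o$ gives $v\in\mathcal V$ with $v(\lambda)>0$ for all nonzero $\lambda\in M^+$.

Identify $M_{\mathbb Q}$ with its dual by the scalar product. Write $v=v_0-u$, with $v_0\perp\Sigma$ and $u$ in the span of $\Sigma$. Then $(u,\sigma)\ge0$ for all $\sigma\in\Sigma$.

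Write $u=u_+-u_-$, where $u_\pm$ are nonnegative combinations of disjoint subsets of $\Sigma$. By (S3),
$$0\le(u,u_-)\le-(u_-,u_-),$$
so $u_-=0$. Hence $(u,\lambda)\ge0$ for dominant $\lambda$. It follows that $v_0(\lambda)\ge v(\lambda)>0$ for nonzero $\lambda\in M^+$.

If $V_\nu\subseteq V_\lambda V_\mu$, then every element of $\mathcal V$ is nonnegative on $\nu-\lambda-\mu$. Since $\pm v_0\in\mathcal V$, we get $v_0(\nu)=v_0(\lambda)+v_0(\mu)$. After clearing denominators, $\deg V_\lambda=v_0(\lambda)$ therefore defines a positive algebra grading. Every $G$-automorphism preserves each $V_\lambda$, so it commutes with the resulting action.

The group $\mathbb C^*$ rescales the $B$-eigenfunctions, so it fixes every $G$-invariant valuation. Thus the open orbit has the same lattice, colours and valuation cone for $G\times\mathbb C^*$ as for $G$. By the Luna–Vust classification [Kn], the action extends to every embedding of the open orbit, including any $G$-resolution. Being connected, $\mathbb C^*$ preserves each of the finitely many $G$-orbits, and hence each $E_i$. ∎

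**Lemma 5.2.** *Let $L$ be a reductive group, possibly disconnected, and let $V$ be an $L$-module. Let $X\subseteq\mathbb P(V)$ be an $L$-stable locally closed subvariety that is $\mathbb Q$-Gorenstein and $L^\circ$-spherical. Let $x\in X$, and let $K$ be a maximal reductive subgroup of $L_x$. Then there is a $K$-stable locally closed subvariety $S\subseteq X$ through $x$ such that:*

1. *$S$ is affine, $\mathbb Q$-Gorenstein and $K^\circ$-spherical.*
2. *The analytic germ $(X,x)$ is isomorphic to $(S,x)\times(\mathbb C^{\dim Lx},0)$.*
3. *Every $L$-resolution of $X$ restricts to a $K$-resolution of $S$, with the same numbers $a_i$.*

*Proof.* The line $x\subset V$ has a $K$-stable complement. So $x$ has an affine chart in $\mathbb P(V)$ that is a $K$-module with origin $x$. In this chart choose a $K$-stable linear complement $N$ to $T_x(Lx)$.

Let $N_0\subseteq N$ be the $K$-stable open neighbourhood of $x$ on which $N$ is transverse to the $L$-orbits. The action map $L^\circ\times N_0\to\mathbb P(V)$ is smooth. So is its base change $L^\circ\times(X\cap N_0)\to X$. Hence $X\cap N_0$ is normal and $\mathbb Q$-Gorenstein. Let $S$ be its connected component through $x$.

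For an $L$-resolution $\pi\colon Z\to X$, the pull-back of $Z$ along the smooth map $L^\circ\times S\to X$ is $L^\circ\times\pi^{-1}(S)$. This proves (3).

By (S1), some Borel subgroup $B\subseteq L^\circ$ has $Bx$ open in $Lx$. By (S4) and Mostow's conjugacy theorem, we may conjugate $B$ by an element of $L_x$ so that $B_x\subseteq K$. The map $B\times^{B_x}N\to\mathbb P(V)$ is then étale at $[1,x]$. By base change, so is
$$B\times^{B_x}S\to X .$$
This proves (2). It also shows that $B$ has an open orbit in $B\times^{B_x}S$. Thus the connected solvable group $B_x^\circ\subseteq K^\circ$ has an open orbit in $S$, and $S$ is spherical.

Finally, the closure $\overline S\subseteq N$ is affine and has a dense $K^\circ$-orbit. Its only closed orbit is therefore $\{x\}$. The closed stable set $\overline S\setminus S$ does not contain $x$, so it is empty. Hence $S$ is affine. ∎

## 6. Proofs of Theorems A and B

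**Theorem 6.1.** *Let $S$ be an affine $\mathbb Q$-Gorenstein spherical $G$-variety with a fixed point $o$. Let a diagonalizable group $A$ act on $S$, commuting with $G$, and fix a $(G\times A)$-resolution $Z\to S$. Then $\varepsilon_A(o)\ge1$, with equality only if $S$ is smooth.*

*Proof.* The point $o$ is the unique closed $G$-orbit, so $A$ fixes it. We use induction on $\dim S$, for all $G$ and $A$ simultaneously. The case of a point is trivial.

Let $\dim S>0$. By Lemma 5.1, we may replace $G$ by $G\times\mathbb C^*$. Thus $G$ contains a central torus $C\cong\mathbb C^*$ that contracts $S$. Let $T_G$ be a maximal torus of $G$, and put
$$L=G\times A,\qquad H=T_G\times A,\qquad T=H^\circ .$$
By Lemma 2.1, $\varepsilon_A(o)=\varepsilon_H(o)$.

By (S2), $S$ is a klt cone for $H$. The set $Z^T$ is finite, because $Z$ is spherical. Each one-dimensional $T$-orbit in $S$ is a $C$-orbit, and so defines a $T_G$-fixed point of $(S\setminus o)/C$. This quotient has finitely many $G$-orbits, so there are finitely many rays. It remains to verify the hypothesis of Corollary 4.2.

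Let $x$ lie on a ray. Choose a maximal reductive subgroup $K\subseteq L_x$ containing $H_x$. Let $S'$ be the slice given by Lemma 5.2, which applies because $S$ embeds in an $L$-module. Then $\dim S'<\dim S$.

Every maximal torus of $L$ contains $C$, and $C$ does not fix $x$. Since $H_x^\circ$ has codimension one in $T$, it is therefore a maximal torus of $K^\circ$.

Conjugation by an element of $H_x$ fixes this torus pointwise. An automorphism of a connected reductive group that fixes a maximal torus pointwise is conjugation by an element of that torus. Hence
$$H_x=A'\cdot H_x^\circ ,$$
where $A'$ is the centralizer of $K^\circ$ in $H_x$. By Lemma 2.1,
$$\varepsilon_H(x)=\varepsilon_{H_x}(x)=\varepsilon_{A'}(x).$$

The last number can be computed on the restricted resolution of $S'$, which has the same fibre over $x$ and the same function $w$. The induction hypothesis applies to $(S',K^\circ,A')$. It gives $\varepsilon_H(x)\ge1$, with equality only if $S'$ is smooth. In that case $S$ is smooth at $x$. Corollary 4.2 completes the proof. ∎

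### Proof of Theorem A(1)

By Sumihiro's theorem, a $G$-stable neighbourhood of $x$ embeds equivariantly in the projective space of a $G$-module. Lemma 5.2 gives an affine spherical slice $S$ with fixed point $o=x$ and $e_{\rm st}(X,x)=e_{\rm st}(S,o)$.

Theorem 6.1 with $A=1$ gives the inequality, and shows that equality implies smoothness. Conversely, $e_{\rm st}(X,x)=1$ at a smooth point. ∎

### Proof of Theorem A(2)

We first record a toric formula. Let $D\subset(\mathbb C^*)^n$ be a finite subgroup. Let $(\mathbb C^n/D,\Delta)$ be the toric pair whose crepant pull-back is $(\mathbb C^n,\sum_j(1-b_j)\{x_j=0\})$, where the $b_j$ are positive rational numbers. Then
$$e_{\rm st}(\mathbb C^n/D,\Delta;0)=\frac{|D|}{b_1\cdots b_n}. \tag{9}$$
Indeed, apply (1) to a toric resolution. Each maximal cone contributes the normalized volume of its intersection with the simplex $\{u\ge0:\sum_j b_ju_j\le1\}$. The relevant lattice contains $\mathbb Z^n$ with index $|D|$, so these volumes sum to the right side of (9).

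Keep the slice $S$, and now write $G$ for the connected reductive group acting on it. We may assume $\dim S>0$. By Lemma 5.2(2) and the contraction of Lemma 5.1,
$$\Gamma:=\pi_1(S_{\rm reg})\cong\pi_1^{\rm reg}(X,x).$$
This group is finite by Braun's theorem on klt singularities [Bra].

Let $\tilde S$ be the normalization of $S$ in the universal cover of $S_{\rm reg}$. The finite map $\tilde S\to S=\tilde S/\Gamma$ is étale in codimension one. So $\tilde S$ is affine and $\mathbb Q$-Gorenstein.

The action of a connected finite cover $\tilde G$ of $G$ lifts to the universal cover of $S_{\rm reg}$ and commutes with $\Gamma$. It extends to $\tilde S$ by normality. Then $\tilde S$ is spherical. The finite fibre over $o$ consists of $\tilde G$-fixed points, so it is a single point $\tilde o$.

By multiplicity-freeness, $\Gamma$ acts by scalars on each simple summand of $\mathbb C[\tilde S]$; compare [Ga1, Lemma 2.4]. Thus $\Gamma$ is abelian, and by (S3) it fixes every $\tilde G$-invariant valuation. An equivariant log resolution $Z\to\tilde S$, with its exceptional prime divisors, is therefore a $(\tilde G\times\Gamma)$-resolution.

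Let $q\colon Z\to Y=Z/\Gamma$ and $\rho\colon Y\to S$ be the natural maps. Define $\Delta$ by $K_Y+\Delta=\rho^*K_S$. Then
$$q^*(K_Y+\Delta)=K_Z+\sum_i(1-a_i)E_i .$$
At $z\in Z$, choose $\Gamma_z$-eigencoordinates adapted to the $E_i$. They identify $(Y,\Delta)$, étale locally at $q(z)$, with a pair as in (9), where $D=\Gamma_z$. Hence $e_{\rm st}(Y,\Delta;q(z))=|\Gamma_z|\,w(z)$.

Compute $e_{\rm st}(S,o)$ on a resolution of $(Y,\Delta)$, integrating first along the fibres over $Y$. This gives
$$e_{\rm st}(S,o)=\int_{\rho^{-1}(o)}e_{\rm st}(Y,\Delta;y)\,de=\int_{F_{\tilde o}}\frac{|\Gamma_z|\,w(z)}{|\Gamma z|}\,de=|\Gamma|\,\varepsilon_\Gamma(\tilde o).$$
By Theorem 6.1, this is at least $|\Gamma|$. If equality holds, then $\tilde S$ is smooth, and $(X,x)$ is a finite quotient of a smooth germ.

Conversely, suppose $(X,x)\cong(\mathbb C^n/D,0)$ with $D\subset GL_n$ finite. By the Chevalley–Shephard–Todd theorem we may assume that $D$ contains no reflections. Then $D\cong\pi_1^{\rm reg}(X,x)\cong\Gamma$ is abelian, so it can be diagonalized. By Artin approximation the two germs have a common étale neighbourhood. Formula (9) with all $b_j=1$ gives $e_{\rm st}(X,x)=|\Gamma|$. ∎

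### Proof of Theorem B

Let $T$ be a maximal torus of $G$. The set $X^T$ is finite, and (1) gives
$$e_{\rm st}(X)-e(X)=\sum_{x\in X^T}\bigl(e_{\rm st}(X,x)-1\bigr).$$
By Theorem A, this is nonnegative, and it vanishes exactly when $X$ is smooth at every point of $X^T$.

A nonempty singular locus contains a closed $G$-orbit. If that orbit is projective, it contains a $T$-fixed point. This proves the equality criterion.

If $X$ is projective, apply Lemma 3.1 to the affine cone over an equivariant projective embedding, with the action of $T\times\mathbb C^*$. It gives $e(X)=|X^T|\ge\dim X+1$. ∎

## 7. Proof of Theorem C

The local statement is preserved by pull-back along the smooth map $G/B\to G/P$, so we may assume $X\subseteq G/B$. By [AS], there is an effective $\Delta$ with $(X,\Delta)$ klt. Since $X$ is $\mathbb Q$-Gorenstein, it is itself klt.

Let $T\subseteq B$ be a maximal torus. A Bott–Samelson resolution $\pi\colon Z\to X$ is a $B$-resolution with $Z^T$ finite.

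Every $B$-orbit contains a $T$-fixed point, so it suffices to treat points $v\in X^T$. We use descending induction in the Bruhat order. The statement is clear in the open cell.

Otherwise, let $U$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup, and put $S=X\cap U^-v$. The action map
$$(U\cap vU^-v^{-1})\times S\to X$$
is an open immersion [KL, Lemma A.4]. Thus $S$ is a klt cone for $T$ with vertex $v$, and $\pi$ restricts to a $T$-resolution of $S$.

Each ray of $S$ has the form
$$U_{-\alpha}v\setminus\{v\}=U_\alpha v'\setminus\{v'\},$$
where $\alpha$ is a positive root, $U_{\pm\alpha}$ are the root subgroups, and $v'=s_\alpha v>v$. In particular, there are finitely many rays.

A point of this ray is $x=uv'$ with $1\neq u\in U_\alpha\subset B$, and its stabilizer in $T$ is $\ker\alpha$. The element $u$ commutes with $\ker\alpha$. So it gives a $(\ker\alpha)$-equivariant isomorphism $F_{v'}\to F_x$ preserving $w$. By Lemma 2.1,
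$$\varepsilon_T(x)=\varepsilon_{\ker\alpha}(v')=\varepsilon_T(v')=e_{\rm st}(X,v').$$
By induction this is at least $1$. If it equals $1$, then $X$ is smooth at $v'$, and so $S$ is smooth at $x$.

Corollary 4.2 now gives $e_{\rm st}(X,v)=\varepsilon_T(v)\ge1$, with equality only if $X$ is smooth at $v$. The converse is clear. The global statement follows by summing over $X^T$, since a nonempty singular locus contains a $T$-fixed point. ∎
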